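\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\title{Property of rapid decay for automorphism groups of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{problem}{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}

\begin{document}

\begin{abstract}
We prove that the groups $\Out(F_n)$ and $\Aut(F_n)$ have the property of rapid decay for every $n$. Consequently, so do all their finitely generated subgroups. The proof combines an extension principle for sets of triangles with Stallings folding and with the compressibility of the words produced by automorphisms.
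\end{abstract}

\maketitle

\section{Introduction}

A finitely generated group has the property of rapid decay, or property RD, if for functions supported in a ball the norm of the convolution operator is at most the $\ell^2$-norm times a polynomial in the radius. Haagerup \cite{Haa} discovered this inequality for free groups. Jolissaint \cite{Jol89,Jol90} built the general theory, and his work, completed by de la Harpe \cite{Har}, covers all hyperbolic groups. The property is an ingredient of the results of Connes and Moscovici \cite{CM} on the Novikov conjecture and of Lafforgue \cite{Laf} on the Baum--Connes conjecture.

The groups $\Out(F_n)$ are usually compared with $\mathrm{GL}_n(\Z)$ and with mapping class groups. For property RD the two comparisons disagree: it fails for $\mathrm{GL}_n(\Z)$ when $n\geq3$ \cite{Jol90}, while Behrstock and Minsky \cite{BM} proved it for mapping class groups. The case of $\Out(F_n)$ with $n\geq 3$ heads the list of open cases in Chatterji's survey \cite{Cha}. Earlier results in this direction concern $\Aut(F_2)$ \cite{BP} and free-by-cyclic groups \cite{GL}.

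The aim of this article is to show that $\Out(F_n)$ and $\Aut(F_n)$ have property RD for all $n$ (Theorem~\ref{thm:main}).

Property RD is an estimate for sums over triangles. The usual way to prove it is to give each triangle a centre for which each side leaves only polynomially many possibilities \cite{CR,DS,BM,Sap}. For mapping class groups the centre comes from the hierarchy machinery, which is not available here. We find instead one free factor at a time. The vertices of a triangle are three bases $A,B,C$ of $F_n$, and we fold $A$ towards $B$. As long as the overlaps created by folding survive rewriting in $C$, the folding can be followed from the side $AC$. Once a long enough word fails to survive, it can be recognized from the side $BC$. At the transition we obtain a free factor recognized by all three sides, and we repeat the argument relative to it.

Our starting point for assembling these steps is Garncarek's theorem \cite{Gar} that property RD passes to extensions with arbitrarily distorted kernel, provided the kernel has RD for the restricted length. The estimate behind it uses no group structure, and we apply it to arbitrary sets of triangles. Exponential distortion is handled by measuring the compressed size of words, as in Schleimer's solution of the word problem in $\Aut(F_n)$ \cite{Sch}.

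Section~\ref{sec:rd} reformulates property RD, and Section~\ref{sec:tame} treats compressed words. Section~\ref{sec:two} contains two counting results for a pair of bases, and Section~\ref{sec:three} compares three bases. The main theorem is proved in Section~\ref{sec:main}. Some consequences are listed in Section~\ref{sec:final}.

\section{Property RD}\label{sec:rd}

A group $\Gamma$ with a word-length has \emph{property RD} if there are $C,s>0$ such that $\norm{f}_{op}\leq Cr^s\norm{f}_2$ for all $f$ supported in the ball $B_r$ of radius $r\geq1$. Here $\norm{f}_{op}$ is the norm of convolution with $f$ on $\ell^2(\Gamma)$.

A \emph{set of triangles} is a finite subset $\cT$ of a product $E_1\times E_2\times E_3$. The coordinates of a triangle are its \emph{sides}. We put
\[
\norm{\cT}=\sup\sum_{(x,y,z)\in\cT}f_1(x)f_2(y)f_3(z),
\]
the supremum being over nonnegative unit vectors $f_i\in\ell^2(E_i)$. A \emph{family} is a collection of sets of triangles, each with a parameter $r\geq 2$. Once a family is given, \emph{bounded} means $O(1)$, and \emph{few} or \emph{polynomial} means $r^{O(1)}$, with constants uniform over all its members and triangles. The family is \emph{good} if $\norm{\cT}$ is polynomial.

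\begin{lemma}\label{lem:rd}
If the sets $\{(x,y,z)\in B_r^3:xyz=1\}$ form a good family, then $\Gamma$ has property RD.
\end{lemma}

\begin{proof}
There is $s$ such that $\norm{f*g}_2\leq r^s\norm f_2\norm g_2$ for $f,g$ supported in $B_r$, $r\geq2$. Put $k_0=f^**f$ and $k_{j+1}=k_j*k_j$. Then $\norm{k_{j+1}}_2\leq(2^{j+1}r)^s\norm{k_j}_2^2$, and the spectral theorem gives
\[
\norm f_{op}^2=\lim_j\norm{k_j}_2^{1/2^j}\leq(4r)^s\norm{k_0}_2\leq 4^sr^{2s}\norm f_2^2.\qedhere
\]
\end{proof}

The next lemma is the computation underlying the extension theorems of \cite{Jol90,Gar}.

\begin{lemma}\label{lem:ext}
Let $\phi=\phi_1\times\phi_2\times\phi_3$, where $\phi_i$ is a function on $E_i$. Then
\[
\norm\cT\leq\norm{\phi(\cT)}\cdot\max_{t}\norm{\cT\cap\phi^{-1}(t)}.
\]
\end{lemma}

\begin{proof}
Let $f_i'(x)$ be the $\ell^2$-norm of $f_i$ on $\phi_i^{-1}(x)$. The sum over the fibre above $(x,y,z)$ is at most its norm times $f_1'(x)f_2'(y)f_3'(z)$, and $\norm{f_i'}_2=\norm{f_i}_2$.
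\end{proof}

A \emph{datum} is any function of the triangle. It is \emph{known} to a side if it takes few values on the triangles with any given value of that side. In proving that a family is good, we say that a datum \emph{may be assumed constant} if it suffices to treat the family of its level sets. This is so in the following cases.
\begin{enumerate}
\item[(R1)] The datum takes few values. In particular, by numbering the possible values, a datum known to a side may be assumed to be a function of that side.
\item[(R2)] The datum has three components, known to the three sides respectively, and its values form a good family. This follows from (R1) and Lemma~\ref{lem:ext}.
\item[(R3)] The datum is known to two sides. This is a case of (R2), since a set of triangles $(x,x,*)$ has norm $1$.
\end{enumerate}
We will make only boundedly many such reductions. By (R1), a construction with boundedly many steps and cases may be assumed to take the same course for all triangles. We use this without comment.

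\section{Compressed words and marked graphs}\label{sec:tame}

A \emph{program} of size $m$ for a word $w$ is a list of $m$ words ending with $w$, each of which is a letter or the concatenation of two earlier ones. By theorems of Hagenah and Lohrey, every subword of $w$, and the free reduction of $w$, then have programs of size polynomial in $m$; see \cite[Sections 2 and 3]{Sch}. The \emph{exponent} of $w$ is the largest $k$ such that $w$ has a nonempty subword $u^k$.

A reduced word is \emph{tame} if it has polynomial exponent and a program of polynomial size. Its length then has polynomial logarithm. Subwords of tame words, and reduced products of boundedly many tame words, are tame. Part (2) below is the standard link between programs and string attractors \cite{KP}.

\begin{lemma}\label{lem:words}
Consider boundedly many tame words.
\begin{enumerate}
\item In each of them, distinct occurrences of a word of length $L$ start at least $L/r^{O(1)}$ apart.
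\item Each has a set of few positions, called \emph{landmarks} and including its ends, such that the first occurrence of any subword contains a landmark.
\item As $u$ ranges over the subwords starting at a fixed position, the set of starting points of occurrences of $u$ in the given words takes few values.
\end{enumerate}
\end{lemma}

\begin{proof}
Two occurrences at distance $s$ give exponent at least $\lfloor L/s\rfloor$, which proves (1).

For (2), unfold the program into a binary tree. Mark the ends and the splitting point of the leftmost node carrying each word of the list. The lowest node containing a first occurrence is such a node.

In (3), the set changes after length $b$ only if some occurrence of the prefix of length $b$ continues differently or reaches an end. By (2) there is such an occurrence starting within $b+1$ of a landmark. Different $b$ give different starting points, and for $L\leq b<2L$ these are all starting points of the prefix of length $L$. By (1) there are few of them, and few powers of two $L$ need to be considered.
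\end{proof}

From now on $F=F_n$.

\begin{lemma}\label{lem:kernel}
Every family of triples $(x,y,z)$ of tame elements of $F$ with $xyz=1$ is good.
\end{lemma}

\begin{proof}
Represent a triangle by vertices $a,b,c$ of the Cayley tree, with median $o$. For an ordered pair $(p,q)$ of them, let $W_L(p,q)$ be the subsegment of $[p,q]$ of radius $4L$ about $o$, if it exists. Let $L\geq1$ be the largest power of two for which the label of some $W_L(p,q)$ also occurs in $[p,o]$, and put $L=1/2$ if there is none. We may assume $L$ constant. On each side, either $W_{2L}$ does not exist or the first occurrence of its label contains $o$. So $o$ is within $16L$ of a landmark of each side.

We find a vertex $m$ whose position is known to all sides. If $L=1/2$, take $m=o$. Otherwise, say $(p,q)=(a,b)$. The first occurrence of the label of $W_L(a,b)$ lies in $[a,o]$, so it contains a landmark of $[a,b]$ and one of $[a,c]$. Take in it the first subsegment of length $6L$ whose distance from $a$ is divisible by $L$. Its label $w$ is known to two sides, so we may assume it constant. The corresponding copy of $w$ in $W_L(a,b)$ has its first $L$ letters in $[a,o]$ and its last $L$ letters in $[o,b]$. Every side contains one of these two pieces, within $O(L)$ of a landmark. By Lemma~\ref{lem:words}(1), every side knows the initial vertex $m$ of this copy.

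Each of $a^{-1}m$, $b^{-1}m$, $c^{-1}m$ is now known to two sides. Once they are constant, a single triangle remains.
\end{proof}

A \emph{marked graph} is a finite based graph $X$ whose fundamental group is identified with $F$. A basis is regarded as a rose, and $g\in F$ as a point of the orbit of the base point in the universal cover $\tilde X$. Our graphs may be finely subdivided, but they have a bounded set of \emph{natural vertices}, including the base point and all vertices of valence other than two. These cut the graph into \emph{natural edges}, which serve as letters for writing paths. A \emph{morphism} is a simplicial map which respects the markings and collapses no edge.

For $\gamma\neq1$, let $\pi^X_\gamma$ be the projection of $\tilde X$ to the axis of $\gamma$, parametrized so that $\gamma$ translates by $1$. Put
\[
\tau(X,Y)=\sup_{\gamma\neq 1}\ \operatorname*{osc}_{g\in F}\big(\pi^Y_\gamma(g)-\pi^X_\gamma(g)\big),
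\]
where $\operatorname{osc}$ is the supremum minus the infimum. This is a variant of the twisting numbers of \cite{Ali,CP}. It is symmetric and satisfies the triangle inequality. Subdividing, or collapsing a forest, changes it by a bounded amount.

The pair $(X,Y)$ is \emph{tame} if $\tau(X,Y)$ is polynomial and, for bases read off from maximal trees, the elements of each basis have programs of polynomial size in the other. This relation is transitive. The graphs of a tame pair have the same tame elements, because the exponent of $g$ in $X$ is $\sup_\gamma\abs{\pi_\gamma^X(g)-\pi_\gamma^X(1)}+O(1)$.

\begin{lemma}\label{lem:tame}
The following pairs are tame.
\begin{enumerate}
\item Two bases differing by an automorphism of word-length $O(r)$.
\item Two marked graphs differing by sliding one end of an edge along a tame path which avoids that edge.
\item The pair $(X,M)$, where $X\to M\to Y$ are surjective morphisms, $(X,Y)$ is tame, $Y$ has boundedly many edges, and the natural edges of $X$ map to tame reduced paths in $Y$.
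\end{enumerate}
\end{lemma}

\begin{proof}
Let $h\colon\tilde X\to\tilde Y$ be a morphism. Define $\tau(h)$ like $\tau(X,Y)$, using $\pi_\gamma^Y(hx)-\pi_\gamma^X(x)$ for all $x\in\tilde X$. Then $\tau(X,Y)\leq\tau(h)$, and the difference is polynomial if natural edges have tame images. For a vertex $\omega$, let $K_\omega$ be the subtree of points covered by the images of two different branches at $\omega$. Let $\kappa(h)$ be the supremum of the number of periods of an axis contained in some $K_\omega$. We claim that
\[
\tau(h)-2\leq\kappa(h)\leq2\tau(h).
\]
Suppose the function defining $\tau(h)$ is larger by $k$ at $x$ than at $x'$. Take $\omega$ on the axis, with coordinate $0$, and translate $x,x'$ by powers of $\gamma$ to have coordinates in $[-1,0)$ and $(0,1]$. The images of their branches cover opposite half-axes, overlapping in at least $k-2$ periods. Conversely, if $K_\omega$ contains $k$ periods, it contains a point $hx=hx'$ at least $k/2$ periods from $h\omega$, say ahead of it, with $\omega\in[x,x']$. One of $x,x'$ is not ahead of $\omega$. This proves the claim.

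For a Nielsen generator the trees $K_\omega$ are bounded, and a product of $O(r)$ generators is given by a program of size $O(r)$ before reduction. This proves (1). In (2), every path in $K_\omega$ starting at $h\omega$ is part of a lift of the sliding path, so $\kappa$ is polynomial. The programs are evident.

In (3), $\kappa(X\to M)\leq\kappa(X\to Y)+1$, which bounds $\tau(X,M)$. Count the images of natural vertices of $X$ as natural. Then each natural edge of $M$ is labelled in $Y$ by a subword of a tame word. It remains to write a natural edge of $X$ in $M$.

Take a program for its label and a word $u$ used in that program. Consider the paths in $M$ labelled $u$ which contain a natural vertex. Such a path is determined by its endpoints, as $M\to Y$ is a homotopy equivalence. Its initial point is determined by a natural edge and a prefix of $u$ which is a suffix of the label of that edge. By Lemma~\ref{lem:words}(1), applied at each dyadic scale, there are few such prefixes. The same holds at the other end. Recording the natural edges entered by each of these few paths gives the required program.
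\end{proof}

\section{Cancellation between two bases}\label{sec:two}

All our trees have trivial edge stabilizers. A surjective morphism between two of them with the same elliptic subgroups is a composition of \emph{folds}, each equivariantly identifying two adjacent edges \cite{Sta,BF91}. A turn is \emph{illegal} if its two edges have the same image in the target, and a path without illegal turns is \emph{legal}. We use bounded cancellation \cite{Coo} in the following form, immediate by induction: after $w$ folds, the image of a geodesic lies within distance $w$ of the geodesic with the same ends.

The \emph{greedy sequence} of a morphism is defined as follows. Halve all edges, so that $F$ preserves the parity of vertices. At each step fold all illegal turns at the vertices of one parity, alternating the parity. Our trees will be covered by legal images of the natural edges of the source. So illegal turns occur only at natural vertices, and a step consists of boundedly many folds. The next lemma is a discrete form of the unfolding principle of Bestvina and Feighn \cite{BF14}.

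\begin{lemma}\label{lem:unfold}
For each illegal turn in a tree of the greedy sequence there is an illegal turn in the source with the following property. If the geodesic between the images of vertices $x,y$ contains the first turn, then $[x,y]$ contains the second.
\end{lemma}

\begin{proof}
It suffices to undo one step, made say at the even vertices. Afterwards an illegal turn is a path $u,v,u'$ with $u,u'$ even. Even vertices have unique preimages, so the preceding geodesic contains the segment between the preimages of $u$ and $u'$. The ends of that segment have the same image in the target, so it contains an illegal turn.
\end{proof}

\begin{proposition}\label{prop:proj}
Let $(X,Y)$ be a tame pair, and let $Q\neq1$ be the fundamental group of a connected subgraph of $X$ and, up to conjugacy, of one of $Y$. Let $p_X,p_Y$ be the projections to the minimal $Q$-subtrees of $\tilde X,\tilde Y$. Then the pairs $(p_X(g),p_Y(g))$, $g\in F$, fall into few $Q$-orbits, and each orbit is attained at a tame $g$.
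\end{proposition}

Here $Q$ is taken to be generated by part of a basis read off from a maximal tree of $X$.

\begin{proof}
For the last statement, write $g\notin Q$ in this basis, and remove the initial letters lying in $Q$. On nonempty prefixes $p_X$ is constant. If $p_Y$ is not, the last letter changing it has a path in $\tilde Y$ which meets the $Q$-subtree. So the prefix ending with that letter is tame modulo $Q$.

Call $Z\subseteq F$ \emph{thin} if its pairs fall into few orbits. A nondegenerate segment $[p_X(z),p_X(zg)]$ is the intersection of $[z,zg]$ with the $Q$-subtree, and likewise for $Y$. This has two consequences.

(a) \emph{If $Z$ is thin and $g$ is tame, then $Zg$ is thin.} Indeed, by Lemma~\ref{lem:words}(2) a tame path has few distinct maximal subpaths in a given subgraph. For the same reason we may move the base points along tame paths, and we put them in the $Q$-subtrees.

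(b) \emph{If $Z$ is thin, $S$ is generated by boundedly many tame elements, and $zSz^{-1}\cap Q=1$ for all $z\in Z$, then $ZS$ is thin.} The based Stallings graph of $S$ has boundedly many natural edges, all tame. The segment $[p_X(z),p_X(zs)]$ lies in a component of the preimage of the $Q$-subgraph, and this component is a tree. Each end of the segment is a frontier point of the component or the base point. Components inside a natural edge have few labels. The others are bounded in number and have boundedly many frontier points.

We show by induction on the rank that every free factor $S\supseteq Q$ with a tame basis is thin. This is clear for $S=Q$. Otherwise, extend a maximal tree of the core of $Q$ in $X$ to one of the core of $S$. This gives tame elements $t_j$ with $S=Q*\langle t_1,\dots,t_k\rangle$. Let $X'$ be the core of $Q$ in $Y$ with a loop attached for each $t_j$. It has a morphism onto the core of $S$ in $Y$. For $g\in S\setminus Q$, the first edge of the path in $\tilde X'$ from the $Q$-subtree to $g$ determines $p_X(g)$.

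The $Q$-subtree embeds in all trees of the greedy sequence. Choose few of these trees, $T_0,\dots,T_m$, including the first and the last, so that the numbers $w_i\geq 1$ of edges of $T_i/S$ outside the $Q$-subgraph satisfy $w_{i-1}=O(w_i)$. At most $w_i$ folds remain after $T_i$. Let $\sigma_i(g)$ be the path in $T_i$ from the $Q$-subtree to $g$. Let $i$ be the largest index such that the first $3w_{i-1}$ edges of $\sigma_{i-1}(g)$ contain an illegal turn, or $i=0$ if there is none.

Suppose that $\sigma_i(g')$ and $\sigma_i(g)$ share their first $Dw_i$ edges, where $D$ is a large constant. The first $3w_i$ of them form a legal path. By bounded cancellation its image ends at least $2w_i$ away from the $Q$-subtree, and so $p_Y(g')=p_Y(g)$. If $i>0$, bounded cancellation also shows that $\sigma_{i-1}(g')$ contains the above illegal turn. By Lemma~\ref{lem:unfold}, the paths $\sigma_0(g)$ and $\sigma_0(g')$ then share an edge. Thus $p_X(g')=p_X(g)$ in either case.

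Let $e$ be the longest natural edge of $T_i/S$ outside the $Q$-subgraph. Its length is comparable to $w_i$, so we can choose $g'$ with $\sigma_i(g')$ crossing $e$ boundedly many times. If $\sigma_i(g)$ is shorter than $Dw_i$, we take $g'=g$. Then $g'=s_0g_1s_1\cdots g_ls_l$, where $l$ is bounded, the $g_j$ come from a bounded set of tame elements, and the $s_j$ lie in the fundamental groups of the components of the complement of $e$. These groups have tame bases. The first contains $Q$ and has smaller rank than $S$, so it is thin. The lifts of components visited later have stabilizers meeting $Q$ trivially. By (a) and (b), these elements $g'$ form a thin set for each $i$.
\end{proof}

We now pass to relative trees. A \emph{free factor system} $\cP$ is the set of conjugacy classes of the subgroups generated by disjoint nonempty subsets $X_1,\dots,X_k$ of a basis $X$, where $k\geq 0$. Such a basis is \emph{adapted} to $\cP$. The system is \emph{proper} if it is not $\{[F]\}$. It is \emph{sporadic} if $F=\langle X_1\rangle*\langle X_2\rangle$, or $k=1$ and $F=\langle X_1\rangle*\Z$. Strictly increasing chains of systems have bounded length, and for $\gamma\in F$ there is a unique smallest system carrying $\cP$ and $\gamma$ \cite[Section 2.6]{BFH}.

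Fix a proper $\cP$. Let $\Omega$ be the disjoint union of $F$ and the set of subgroups belonging to the classes in $\cP$. The latter elements are called \emph{peripheral} vertices. An adapted basis $X$ defines a tree $T_X$ with vertex set $\Omega$: join $g$ to each $g\langle X_i\rangle g^{-1}$, and to $gx$ for each $x\in X\setminus\bigcup X_i$.

Let $\hat X$ be the graph with a loop for each such $x$ and with $k$ stalks ending in roses on the $X_i$. Then $T_X$ is obtained from its universal cover by collapsing the lifts of the roses. A segment of $T_X$ is \emph{tame} if it comes from a tame path, and an \emph{occurrence} of a segment is an $F$-translate. Lemma~\ref{lem:words} holds for tame segments, once we add to the landmarks their neighbours on the segment within distance two.

Let $(X,Y)$ be a tame pair of adapted bases. After subdivision, the identity of $\Omega$ extends to a morphism $T_X\to T_Y$. Let $T$ be obtained from $T_X$ by some folds towards $T_Y$, and put $M=T/F$. The images of the original edges of $T_X$ are legal and cover $T$; we call them \emph{$X$-paths}. The natural vertices of $T$ are the branch points and the points of $\Omega$. The number of natural edges of $M$ is at most some $N=N(n)$.

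The tree $T$ is the collapse of a marked graph $\hat M$ forming a tame pair with $Y$. To see this, map $\hat X$ to $\hat Y$, taking roses into roses. Perform the same folds, also folding edges over the roses whenever possible, and apply Lemma~\ref{lem:tame}(3).

Let $H\subseteq M$ be a subgraph containing $\Omega/F$, each of whose components meets $\Omega/F$ or contains a circle, and let $\tilde H$ be its preimage. The parts of natural edges outside $H$ are the \emph{outer edges}; there are at most $N$ of them. A \emph{handle} is an embedded circle in $M/H$. Handles exist unless $H=M$. The bounded quantity $2b_1(H)-b_0(H)$ increases when a handle is added, and does not decrease when $H$ is replaced by its image under a fold. So handles can be added only boundedly many times. We call $H$ \emph{legal} if $\tilde H$ has no illegal turn. A fold embeds a legal $H$ unless there is a handle of length at most two.

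A \emph{cancellation path} of $(X,Y)$ is a segment $[\omega,\xi]_Y\cap[\omega,\eta]_Y$ of $T_Y$, where $\omega,\xi,\eta\in\Omega$ and $\omega\in[\xi,\eta]_X$.

\begin{proposition}\label{prop:cancel}
There are $c=c(n)>0$ and a list $\cL$ of few tame segments of $T_Y$ such that every subsegment $u$ of a cancellation path has a subsegment of length at least $c\abs u$ which occurs in a member of $\cL$.
\end{proposition}

\begin{proof}
Put representatives of the edges and of the $X$-paths in $\cL$. We may then suppose $\abs u$ large. Let $\lambda$ be a power of two comparable to $\epsilon\abs u$, where $\epsilon=\epsilon(n)$ is small. There are few possible $\lambda$.

Consider the greedy sequence. Start at time $s_0=0$ with $H_0=\Omega/F$. Given a legal $H_i$ at time $s_i$, let $t_i\geq s_i$ be the first time at which it has a handle of length at most $\lambda$. It stays embedded until then. Add this handle, and follow the image of the resulting subgraph until the first time $s_{i+1}$ at which it is legal. Call that image $H_{i+1}$. There are boundedly many stages, and each $H_i$ has $O(\lambda)$ edges. A subgraph with an illegal turn loses an edge within two steps, so $s_{i+1}-t_i=O(\lambda)$. All these choices depend only on $X$, $Y$ and $\lambda$.

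Let $u$ lie in the cancellation path of $\omega,\xi,\eta$, and let $\sigma_t=[\omega,\xi]\cap[\omega,\eta]$ at time $t$. By Lemma~\ref{lem:unfold}, $\sigma_t$ is legal, so it embeds in $T_Y$. It covers an initial part of $u$, whose length goes from $0$ to $\abs u$ in bounded steps. Hence for some $i$, with $s=s_i<t=t_i$, a subsegment $u'\subseteq u$ of length at least $c_1\abs u$ is covered by $\sigma_t$ and has no edge covered by $\sigma_s$. Here $c_1>0$ does not depend on $\epsilon$.

View $u'$ inside $\sigma_t$. If it runs along a natural edge for length $\lambda/4N$, we are done, since natural edges lie in $X$-paths. Otherwise the outer edges crossed by $u'$ contain no handle, as handles at time $t$ are longer than $\lambda/2$. So after removing $O(\lambda)$ edges at each end, $u'$ lies in a component of $\tilde H_i$, and even in the minimal subtree $Z$ of its stabilizer $Q$.

The tree $Z$ is the same at times $s$ and $t$. Let $p_s,p_t$ be the projections to it. The projection of $\sigma_t$ joins $p_t(\omega)$ to the median of $p_t(\omega),p_t(\xi),p_t(\eta)$, and likewise for $s$. Since $u'$ lies in $\sigma_t$ and has no edge in $\sigma_s$, it is covered by the three segments $[p_s(x),p_t(x)]$ with $x\in\{\omega,\xi,\eta\}$.

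Apply Proposition~\ref{prop:proj} to the graphs $\hat M$ at times $s$ and $t$. It shows that for $x\in F$ these segments fall into few orbits and are tame. A peripheral $x$ either lies in $Z$ or has the same two projections as some element of $F$. We add these segments to $\cL$, for all $\lambda$, $i$ and components of $H_i$.
\end{proof}

\section{Comparing three bases}\label{sec:three}

A \emph{triangle in $\Aut(F)$} is an orbit of triples $(A,B,C)$ of ordered bases, and its sides $AB$, $BC$, $AC$ are the orbits of the pairs. A \emph{triangle in $\Out(F)$} is defined in the same way, with each basis taken up to conjugacy. A triangle is \emph{tame} if it has representatives forming three tame pairs.

In this section $n\geq 2$, and we assume inductively that families of tame triangles in $\Aut(F_m)$ are good for $m<n$. We consider a family of tame triangles in $\Out(F)$ whose three bases are adapted to a proper system $\cP$. We take $A$ to be the standard basis, so that $\Omega$ and $T_A$ are fixed.

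Fix three distinct attracting ends $\zeta_1,\zeta_2,\zeta_3$ of hyperbolic elements in $T_A$. Conjugate $B$ so that, in $T_B$, the vertex $1$ is the first element of $F$ on the ray from the median of these ends to $\zeta_1$. Do the same with $C$. The pairs remain tame, since by the Fine--Wilf periodicity lemma the common prefix of two such ends is tame. Now $T_B$ and $T_C$ are functions of the sides $AB$ and $AC$ respectively. The word \emph{known}, used alone, means known to both $AB$ and $AC$.

An oriented edge of $T_B$ or $T_C$ defines a \emph{half-space}, the subset of $\Omega$ towards which it points. We compare the two systems of half-spaces, as in Guirardel's core \cite{Gui}. A segment of $T_B$ whose first and last edges have half-spaces $b\supseteq b'$ is \emph{robust} if $b\supseteq c\supseteq b'$ for some half-space $c$ of $T_C$. Let $\rho(u)$ be the largest number of edge-disjoint robust subsegments of $u$. Then
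\begin{equation}\label{eq:add}
\rho(u)+\rho(u')\leq\rho(uu')\leq\rho(u)+\rho(u')+1.
\end{equation}
So the \emph{$\rho$-distance} $\rho(\xi,\eta)=\rho([\xi,\eta]_B)$ satisfies the triangle inequality up to an error $1$.

Define $\rho'$ on $T_C$ symmetrically. A segment $u$ with $\rho(u)=k$ gives $k$ nested half-spaces of $T_C$, with half-spaces of $T_B$ between them. They span a segment $u'$ of $T_C$ with
\begin{equation}\label{eq:transfer}
\rho'(u')\geq\lfloor k/2\rfloor,\qquad u\subseteq[\xi,\eta]_B\ \Longrightarrow\ u'\subseteq[\xi,\eta]_C.
\end{equation}
In particular, bounded $\rho$-distance and bounded $\rho'$-distance mean the same. Cancellation paths of $(C,B)$ have $\rho=0$, since no half-space of $T_C$ separates $\omega\in[\xi,\eta]_C$ from both $\xi$ and $\eta$. Hence each of $[\xi,\eta]_B$ and $[\xi,\eta]_C$ lies within bounded $\rho$-distance of the other, and $u'$ lies within bounded $\rho$-distance of $u$.

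\begin{lemma}\label{lem:list}
There are $c>0$ and a list $\cL$ of few tame segments of $T_B$, which written in the basis $B$ depends only on the side $BC$, with the following property. Every segment $u$ with $\rho(u)=0$ has a subsegment of length at least $c\abs u$ occurring in a member of $\cL$.
\end{lemma}

\begin{proof}
As $u$ is not robust, the sets of vertices beyond its two ends have intersecting convex hulls in $T_C$. Let $\omega$ lie in both hulls. The projection of $\omega$ cuts $u$ into two parts, each trivial or contained in a cancellation path of $(C,B)$ starting at $\omega$.

These paths depend on our normalization, which involves $A$. Let $C_0$ be a conjugate of $C$ forming a tame pair with $B$, chosen using only the side $BC$. It gives a second map $h\colon T_C\cong T_{C_0}\to T_B$. For the translates of $\zeta_1,\zeta_2,\zeta_3$ by any $g\in F$, the image under $h$ of their median in $T_C$ is joined to their median in $T_B$ by a cancellation path of $(C_0,B)$. So $[g,h(g)]_B$ is covered by such a path, a $C_0$-path and an edge. Peripheral vertices are fixed by $h$.

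It follows that every cancellation path of $(C,B)$ is covered by boundedly many segments of these three kinds. The list of Proposition~\ref{prop:cancel} for $(C_0,B)$ is therefore as required.
\end{proof}

Next we deal with the infinitely many edges at a peripheral vertex $v$. Its stabilizer $P$ permutes them simply transitively. For a vertex or end $\xi\neq v$, let $d_X(\xi)$ be the edge of $T_X$ at $v$ pointing to $\xi$.

If $P$ is not cyclic, identify the edge from $v$ to $g$ with the basis $gX_ig^{-1}$ of $P$, and let $\delta(v,\xi)$ be the expression of $d_B(\xi)$ in the basis $d_A(\xi)$. If $P$ is cyclic, number the edges equivariantly by integers and let $\delta(v,\xi)=d_B(\xi)-d_A(\xi)$, normalized to vanish somewhere. In both cases, given $\delta(v,\xi)$, each of $d_A(\xi)$ and $d_B(\xi)$ determines the other.

\begin{lemma}\label{lem:delta}
Let $v$ and $\xi\in\Omega$ be chosen in any way for each triangle. Then $\delta(v,\xi)$ may be assumed constant.
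\end{lemma}

\begin{proof}
Choose an end $\zeta$ with $d_B(\zeta)=d_B(\xi)$. If $\xi=g\in F$, one of the $g\zeta_j$ will do. If $\xi=g\langle A_j\rangle g^{-1}$, one of $g\zeta_1$, $ga\zeta_1$ will do, where $a\in A_j$. The pair $(d_A(\xi),d_A(\zeta))$ lies in one of boundedly many orbits, so it suffices to treat $\zeta$.

If $P$ is cyclic, then $\abs{\delta}\leq\tau(A,B)+O(1)$ and (R1) applies. Otherwise $(d_A(\zeta),d_B(\zeta),d_C(\zeta))$ is a triangle in $\Aut(P)$, unchanged by conjugating $A$, $B$ or $C$. The end $\zeta$ has the same projections as the elements of $F$ close to it. So by Proposition~\ref{prop:proj}, each side of this triangle is known to the corresponding side of $(A,B,C)$, and is given by programs of polynomial size. Its value of $\tau$ is at most that of the original side, being computed from the projections of the ends $p\zeta$, $p\in P$. Thus these triangles are tame. As $P$ has rank less than $n$, (R2) applies.
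\end{proof}

The side $AC$ does not see the tree $T_B$, so it has to locate segments of $T_B$ indirectly. A \emph{site} is a segment $w$ of $T_B$ with $\rho(w)$ bounded, equipped with
\begin{itemize}
\item a \emph{witness} $(\xi,\eta)\in\Omega^2$, such that $[\xi,\eta]_B$ is tame and contains $w$;
\item \emph{pins} $q_B,q_C\in\Omega$ at bounded $\rho$-distance from $w$, such that the $F$-orbit of $(\xi,\eta,q_X)$ is known to the side $AX$, for $X=B,C$.
\end{itemize}
Translates of a site carry the translated data. Two sites are \emph{linked} if the $F$-orbit of the pair of their witnesses is known. A site and a vertex of $\Omega$ are linked if the orbit of the witness and the vertex is known. Witnesses and elements of $F$ have trivial stabilizers, so linking is transitive along bounded chains of these. It need not be transitive through a peripheral vertex.

\begin{lemma}\label{lem:link}
\begin{enumerate}
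\item A segment $w$ of an $A$-path with $\rho(w)$ bounded can be made a site. If it contains an end of this $A$-path, the site can be taken linked to that end.
\item Two sites sharing a segment with $\rho\geq4$ are linked.
\item Let two sites be linked to a peripheral vertex $v$ and contain edges at $v$ which coincide or form a turn of an $A$-path. Then they may be assumed linked.
\item A segment covered by boundedly many pairwise linked sites can be made a site linked to them.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $w$ contains an end of the $A$-path, use that path as witness and that end as both pins. In general, use as witness an $A$-path in which $w$ is the first occurrence of its orbit, and let $q_B$ be a landmark in $w$. If the part of the path before or after $w$ has $\rho=0$, let $q_C$ be the corresponding end.

Otherwise, the nearest robust segments before and after $w$ give half-spaces $c\supseteq c'$ of $T_C$. They span a segment $w'$ of the witness geodesic in $T_C$, at bounded $\rho$-distance from $w$. We claim that $w'$ is a first occurrence, so that we can take a landmark $q_C$ in it. Suppose $gw'$ is an earlier one, so $gc\supsetneq c$. Then $gw$ lies on the $A$-path, necessarily later than $w$, so $gb\subsetneq b$ for the first half-space $b$ of $w$. For large $k$ the vertex $g^k$ then lies in $b$ but not in $c$. This contradicts $b\subseteq c$.

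(2) Fix $X\in\{B,C\}$ and work in $T_X$, writing $\rho$ for $\rho'$ if $X=C$. By \eqref{eq:transfer}, the two witness geodesics share a segment $s$ with $\rho(s)\geq2$. Project the pins to their geodesics. They remain at bounded $\rho$-distance from $s$.

The first occurrence of $s$ on the first geodesic contains a landmark, which cuts it in two. By \eqref{eq:add}, one of the two corresponding parts $s'$ of $s$ has $\rho(s')\geq1$. Apply Lemma~\ref{lem:words}(3) to the two geodesics with both orientations. It shows that the set of occurrences of $s'$ in them is one of few sets determined by the side $AX$.

Between a pin and $s'$ there are only boundedly many disjoint occurrences, since each has $\rho\geq 1$. By Lemma~\ref{lem:words}(1) there are few occurrences there altogether. So $AX$ knows the position of $s'$ on each geodesic. As edge stabilizers are trivial, this determines their relative position.

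(3) Translate so that $v=\langle A_i\rangle$. For the two sites $w,w'$ there are $p,p'$ in its stabilizer such that $pw$ and $p'w'$ have known witnesses. Their edges at $v$ are $d_B(\xi)$ and $d_B(\xi')$ with $\xi,\xi'$ known. By Lemma~\ref{lem:delta} we may assume these edges known. We must determine $pp'^{-1}$.

If the edges of $w,w'$ coincide, it is the element taking $d_B(\xi')$ to $d_B(\xi)$. Otherwise the edges of $pw$ and $pw'$ are $d_B(\eta)$ and $d_B(\eta')$ for an $A$-path $[\eta,\eta']_B$ with $v$ in its interior, so $d_A(\eta)=d_A(\eta')$. Once $\delta(v,\eta)$ and $\delta(v,\eta')$ are constant, $d_B(\eta)=d_B(\xi)$ determines $d_B(\eta')$. The element $pp'^{-1}$ takes $d_B(\xi')$ to this edge.

(4) Take the backward end of the witness of a site containing the first edge, and the forward end of the witness of a site containing the last edge. Keep the pins of the former.
\end{proof}

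\section{Property RD for automorphism groups}\label{sec:main}

We can now turn to the main result. Its proof is completed at the end of the section.

\begin{theorem}\label{thm:main}
For every $n$, the groups $\Out(F_n)$ and $\Aut(F_n)$ have property RD.
\end{theorem}

We keep the setting of Section~\ref{sec:three}. The inductive step is the following.

\begin{proposition}\label{prop:step}
If $\cP$ is not sporadic, we may assume that there is a proper free factor system $\cP'$, strictly larger than $\cP$, which is known to all three sides and has an adapted basis forming a tame pair with $A$.
\end{proposition}

Here an object defined up to conjugacy in $F$ is known to $BC$ if its expression in the basis $B$, or equivalently in $C$, is.

Let $T$ be obtained by folding $T_A$ towards $T_B$, and let $M=T/F$. Segments of $A$-paths in $T$ embed in $T_B$, and we apply $\rho$ and the terms of Section~\ref{sec:three} to them through their images. We record the part of $T$ that the side $AC$ can follow.

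A \emph{scaffold} is an $F$-invariant set of sites lying on $A$-paths of $T$, called \emph{strands}, with boundedly many orbits. Let $\tilde H$ be the union of $\Omega$ and the strands, and $H=\tilde H/F$. We require the following.
\begin{enumerate}
\item[(S1)] Strands through a common non-peripheral vertex are linked, and each strand is linked to the vertices of $\Omega$ lying on it.
\item[(S2)] The \emph{multiplicity}, the largest total number of times that representatives of the orbits of strands pass through a point of $M$, is bounded.
\item[(S3)] A component of $H$ missing $\Omega/F$ contains a circle and the image of a strand with $\rho\geq4$.
\end{enumerate}
From (S1), (S2) and Lemma~\ref{lem:link}(3) we obtain:
\begin{itemize}
\item[$(*)$] If $z\subseteq\tilde H$ is a segment of an $A$-path running along boundedly many natural edges, then boundedly many strands share an edge with $z$, and they may be assumed pairwise linked.
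\end{itemize}

With $c$ as in Lemma~\ref{lem:list}, put $K_0=1$, $K_m=\lceil10/c\rceil K_{m-1}^2$ and $K=K_N$. An \emph{exit} is a segment $z\subseteq\tilde H$ of an $A$-path which consists of $K$ natural edges and has $\rho(z)=0$.

\begin{lemma}\label{lem:exit}
If a scaffold has an exit, we may assume that there is an element $\gamma$, hyperbolic in $T$, whose conjugacy class is known to all three sides, and such that a proper system carries $\cP$ and $\gamma$. It is represented by a tame loop in $\hat M$ crossing boundedly many natural edges of $M$.
\end{lemma}

\begin{proof}
Suppose a segment consists of $K_m$ natural edges from at most $m$ orbits, and let $e$ be a longest one. If $K_{m-1}$ consecutive edges avoid the orbit of $e$, pass to them and repeat. Starting from the exit, we reach a segment $z$ in which any $K_{m-1}$ consecutive edges include $e$. Then $c\abs z\geq10K_{m-1}\abs e$. By Lemma~\ref{lem:list}, a subsegment of length $O(\abs e)$ containing three consecutive crossings $\tilde e,g_1\tilde e,g_2\tilde e$ of $e$ occurs in a member of $\cL$.

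Move this subsegment to its first occurrence there, which contains a landmark. The edge $\tilde e$ contains a block whose length $L$ is a power of two comparable to $\abs e$, and which starts at a distance divisible by $L$ from that landmark. There are few such blocks, and each has few occurrences of either orientation within distance $O(L)$. So $BC$ knows the pair $(g_1,g_2)$ up to conjugacy. So do $AB$ and $AC$, by $(*)$ applied to a strand sharing an edge with $\tilde e$ and its translates by $g_1,g_2$.

If two consecutive crossings have the same orientation, let $\gamma$ take one to the other. It crosses $e$ once, so $F$ is the free product of $\langle\gamma\rangle$ and a subgroup carrying $\cP$.

Otherwise $g_1$ and $g_2g_1^{-1}$ stabilize the components of $T\setminus F\tilde e$ at the two ends of $g_1\tilde e$. These stabilizers form a proper system carrying $\cP$. If either element is hyperbolic, let it be $\gamma$. If not, they fix peripheral vertices $v_1,v_2$ in these components, and their product $\gamma=g_2$ is hyperbolic. Reattach the ends of $g_1\tilde e$ equivariantly at $v_1,v_2$, and collapse its orbit. The vertex groups of the resulting tree form a system carrying $\cP$ and $\gamma$. It is proper because $\cP$ is not sporadic.

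In each case $\gamma$ is obtained by closing up a subpath of an $A$-path, which gives the last statement.
\end{proof}

The next lemma is the Whitehead algorithm for free products, as in \cite[Section 5]{GH}, with control on the elements used.

\begin{lemma}\label{lem:whitehead}
For such $\gamma$, the smallest system $\cP'$ carrying $\cP$ and $\gamma$ has an adapted basis forming a tame pair with $A$.
\end{lemma}

\begin{proof}
Forget the subdivision of $T$. Then $\gamma$ has bounded length, and its turns at peripheral vertices are given by tame elements. Let $D$ be the component of the union of the axes of conjugates of $\gamma$ which contains the axis of $\gamma$, and let $G$ be its stabilizer. Together with the peripheral classes not represented in $D$, it forms a system with a tame adapted basis. If this is $\cP'$, we are done. Otherwise we modify $T$, keeping the length of $\gamma$ and increasing the number of orbits of non-peripheral vertices on its axis. This can happen only boundedly many times.

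Since $\cP'$ is smaller, there is a $G$-tree with the same vertex stabilizers as $D$ in which the union $U$ of the axes is disconnected. Subdivide it and map it onto $D$ by a morphism. Fold illegal turns of the axes until they are legal; $U$ stays disconnected. Continue folding, and consider the last fold before which $U\to D$ is not injective. It identifies a non-peripheral vertex $y\in U$ with another vertex of $U$, at a vertex $v$ of $D$.

Let $d$ be the image of the folded edge ending at $y$, and let $E\neq\emptyset$ consist of the images of the other edges of $U$ at $y$. As oriented edges leaving $v$, these lie in distinct orbits. Every turn of an axis at $v$ with one edge in $E$ has its other edge in $E\cup\{d\}$. If $v$ is not peripheral, some turn of an axis at $v$ avoids $E$. Shrink $E$ so that it is connected by turns of axes.

If $v$ is peripheral, these turns are given by tame elements. So after boundedly many slides as in Lemma~\ref{lem:tame}(2), the edges of $E$ are attached at one point of the lifted rose, and so is $d$ if a turn joins it to $E$. Now move $E$ equivariantly to a new vertex, joined to $v$ by a new edge. If a turn joins $E$ to $d$, slide the end of the new edge from $v$ along $d$. This is the required modification.
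\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
By the last two lemmas, we are done as soon as a scaffold has an exit. Fix a large constant $R=R(n)$. Start with $T=T_A$, taking as strands the $A$-paths with $\rho\leq R$, each its own witness. We proceed in rounds. At the start of each, all strands have $\rho\leq R$, and every handle has an outer edge with $\rho>R$. Each round adds a handle and at most $N$ orbits of strands. So the numbers of rounds and of orbits are bounded in terms of $n$.

\smallskip
\emph{Step 1: making $H$ legal.} There is a constant $\mu_0$ such that multiplicity above $\mu_0$ forces some strand to cross $(R+1)K$ natural edges. By \eqref{eq:add}, such a strand contains an exit.

Suppose the multiplicity is at most $\mu_0$ and $\tilde H$ has an illegal turn. Its edges lie in strands $w,w'$, which we may assume linked, by (S1) or Lemma~\ref{lem:link}(3). Fold $w$ and $w'$ together, edge by edge, until they diverge in $T_B$, or one ends, or the multiplicity exceeds $\mu_0$. A fold at most doubles the multiplicity, so (S2) persists. So does (S3).

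To check (S1), note that a new vertex is a class of old vertices. The relation is generated by pairs lying on translates $gw,gw'$, which are linked. A non-peripheral class has trivial stabilizer, so its size is at most the multiplicity. Hence any two strands through it are joined by a bounded chain of links. In a class containing $v\in\Omega$, a shortest chain from a given member to $v$ meets each orbit at most once. So it is bounded too, and the strands through the class are linked to $v$.

Repeat this operation. Each completed operation creates a new orbit of pairs of oriented strands which overlap in $T$ up to the forward end of their overlap in $T_B$. While the multiplicity is bounded, there are boundedly many orbits of overlapping pairs. So after boundedly many operations we have an exit or $H$ is legal. The outer edges have not changed.

If now $H=M$, then $T=T_B$. Every edge lies in a strand linked to both its endpoints, so the orbits of edges of $T_B$ are known. If $B$ has a letter $b$ outside the $B_i$, add $[\langle b\rangle]$ to $\cP$. Otherwise $\cP$ has at least three classes, and we replace two of them by $[\langle B_1,B_2\rangle]$. The resulting $\cP'$ is as required. So suppose $H\neq M$.

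\smallskip
\emph{Step 2: finding a short handle.} The \emph{weight} of a handle is the sum of $\rho$ over its outer edges. Perform arbitrary folds until some handle has weight at most $R$. This happens at the latest at $T_B$, and until then $H$ is unchanged.

A fold lowers the least weight by at most a constant depending on $n$. Indeed, the preimage of a handle, with the two folded edges added, contains a handle, and \eqref{eq:add} applies. So for $R$ large, every handle still contains an outer edge with $\rho\geq4$. Call such outer edges \emph{big}, and the others \emph{small}.

\smallskip
\emph{Step 3: linking the outer edges to the scaffold.} A \emph{port} is the shortest segment with $\rho\geq 4$ at one end of a big edge. Make the ports sites by Lemma~\ref{lem:link}(1).

Let $Z$ be a component of $T$ with the interiors of the big edges removed. The small edges contain no handle, so $Z$ contains at most one component of $\tilde H$. Each component of $Z\setminus\tilde H$ is a tree with at most $N$ small edges, which we call a \emph{bush}. It equals $Z$ or is attached to $\tilde H$ at one point, its \emph{root}. The root of a port is that of the bush where it starts, or its initial vertex if that lies in $\tilde H$.

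A \emph{passage} is the intersection of an $A$-path with $Z$, together with the ports by which the path leaves. Each of its ends is a port or an end of the $A$-path. A path in $T_A$ maps to a concatenation of $A$-paths, which can return to $Z$ only through the port by which it left. Since $T_A$ is connected, every port is joined by a chain of passages to a passage ending in $\Omega$ if $Z$ meets $\Omega$, and to every other port of $Z$ if it does not.

Call a port \emph{anchored} if it is linked to a strand through its root, or its root lies in $\Omega$ and is linked to it. We claim that, unless there is an exit, all ports with a root may be assumed anchored. Consider a passage, and let $z$ be its intersection with $\tilde H$.

Suppose first that $z$ contains $4K$ natural edges. For a port of the passage, let $z'$ be the part of $z$ from its root to the end of the first $4K$ of them. As there is no exit, $\rho(z')\geq4$. By $(*)$ and Lemma~\ref{lem:link}(4), $z'$ is a site linked to a strand through the root. The segment from the port to the end of $z'$ is a site by Lemma~\ref{lem:link}(1). It is linked to the port and to $z'$ by Lemma~\ref{lem:link}(2). So the port is anchored.

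Otherwise the whole passage is a site, linked to both its ends. Suppose one end is in $\Omega$ or is an anchored port. If $z$ has no edge, a port at the other end has the same root, so it is anchored. If $z$ has an edge, the passage is linked to a strand containing its first edge, by (S1) or Lemma~\ref{lem:link}(3). By $(*)$ it is linked to a strand containing its last edge, so again a port at the other end is anchored.

If $Z$ meets $\tilde H$ but not $\Omega$, we still need one anchored port. By (S3), $Z$ contains a strand with $\rho\geq4$, and this strand lies in a passage. In the first case above, its ports are anchored. In the second, the passage is linked to the strand by Lemma~\ref{lem:link}(2), and its ports are anchored by $(*)$. Being anchored is $F$-invariant and there are at most $2N$ orbits of ports. So boundedly many of these deductions prove the claim.

Next, any two ports of one bush may be assumed linked. A passage staying in the bush links its two ports. If there is no root, connectivity finishes the argument. If there is one, connectivity links each port to a port with a passage reaching the root. For two ports of the latter kind, the segments from them to the root are sites with the same last edge. As the ports are anchored, these sites are linked by (S1) or Lemma~\ref{lem:link}(3).

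\smallskip
\emph{Step 4: enlarging the scaffold.} Form the union of $H$ and the outer edges with $\rho\leq R$. Keep the components which meet $H$ or contain a circle, and declare their outer edges to be new strands.

A big one is a site linked to its two ports. A small one lies on a segment of an $A$-path continuing to a port of its bush, and we give it the witness and pins of that segment. So (S1) follows from Step~3. The multiplicity grows by at most $2N$. Condition (S3) holds because every handle contained a big edge. We have added the handle found in Step~2, and every remaining handle has an outer edge with $\rho>R$. The next round can begin.

As the number of rounds is bounded, we end with an exit or with $H=M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Triangles whose sides have word-length at most $r$ are tame by Lemma~\ref{lem:tame}(1). By Lemma~\ref{lem:rd}, it suffices to show that every family of tame triangles in $\Out(F_n)$ or $\Aut(F_n)$ is good. We use induction on $n$. For $n\leq1$ the groups are finite.

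For $\Out(F)$, we treat families whose three bases are adapted to a proper system $\cP$, by downward induction on $\cP$. The case we need is $\cP=\emptyset$.

Suppose $\cP$ is sporadic. Let $v,v'$ be peripheral vertices adjacent in the Bass--Serre tree of the one-edge free splitting determined by $\cP$. The edges of $T_B$ pointing from $v$ to $v'$ and from $v'$ to $v$ give bases of their stabilizers. By Lemma~\ref{lem:delta}, or by (R1) for a cyclic stabilizer, we may assume these bases constant. They determine $B$ up to conjugacy and boundedly many choices, except when $F=\langle a\rangle*\langle t\rangle$ and $\cP=\{[\langle a\rangle]\}$. In that case $B$ is conjugate to $\{a^{\pm1},(ta^k)^{\pm1}\}$ with $k$ polynomial. So we may assume the side $AB$ constant. Then each of the other sides determines the triangle, and the norm is at most $1$.

If $\cP$ is not sporadic, take $\cP'$ from Proposition~\ref{prop:step}. Its expression in each of $A,B,C$ is known to two sides, so may be assumed constant. In each member of the family, three fixed tame changes of basis then make $A,B,C$ adapted to $\cP'$. They act bijectively on triangles and on sides, so they preserve the norm. The new family is good by the downward induction.

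Finally, take a family of tame triangles in $\Aut(F)$. By (R2), we may assume their images in $\Out(F)$ constant. The triangles then have the form
\[
(aA_0a^{-1},\,bB_0b^{-1},\,cC_0c^{-1})
\]
for a fixed tame triple $(A_0,B_0,C_0)$. Their sides correspond to the tame elements $a^{-1}b$, $b^{-1}c$, $c^{-1}a$, so the family is good by Lemma~\ref{lem:kernel}.
\end{proof}

\section{Final remarks}\label{sec:final}

Property RD passes to subgroups with the restricted length. Hence every finitely generated subgroup of $\Out(F_n)$ or $\Aut(F_n)$ has it, however distorted it is. This includes mapping class groups of punctured surfaces, for which we obtain a proof of the theorem of \cite{BM} that does not use curve complexes.

The standard consequences of property RD now apply to $\Gamma=\Out(F_n)$ and $\Gamma=\Aut(F_n)$. The rapidly decreasing functions form a dense subalgebra of $C^*_r(\Gamma)$ with the same $K$-theory \cite{Jol89}. A finitely supported symmetric probability measure $\mu$ satisfies $\mu^{*2k}(1)\geq c_\mu k^{-2s}\norm\mu_{op}^{2k}$, where $s$ is the exponent in the RD inequality; see \cite{Cha}. By the Cauchy--Schwarz inequality, finite sets $X\subseteq B_r$ and $Y\subseteq\Gamma$ satisfy $\abs{XY}\geq\abs X\abs Y/(Cr^s)^2$, as in \cite{Sap}.

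Our proof passes through many polynomial bounds, and it gives no useful estimate for the exponent.

\begin{problem}
Determine the infimum of the exponents $s$ for which the RD inequality holds in $\Out(F_n)$. Does it grow linearly with $n$?
\end{problem}

\end{document}
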